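\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\no}{\mathbf{No}}
\newcommand{\rf}{\mathbf{k}}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tdc}{T^{dc}_{\exp}}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rank}{rank}
\numberwithin{equation}{section}

\title{Exponential fields and Taylor's inequalities}
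\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We develop an Artin--Schreier theory for exponential fields. We prove that every ordered field with an exponential lying above its Taylor polynomials of odd degree embeds in a definably complete field with $\exp'=\exp$, and that the theory of the latter fields is model complete. Thus the theory of Dahn and Wolter has a model companion, and the real exponential field is effectively model complete. We also solve Hilbert's 17th problem for exponential polynomials, with computable bounds, and characterise the exponential subfields of the surreal numbers which contain $\R$. These results do not depend on Schanuel's conjecture.
\end{abstract}
\maketitle

\section{Introduction}

We consider ordered fields $\K$ with a morphism $E:(\K,+)\to(\K^{\times},\cdot)$ satisfying \textbf{Taylor's inequalities}
\[
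E(x)\ \geq\ p_n(x):=1+x+\frac{x^2}{2!}+\dots+\frac{x^n}{n!}\qquad(n\text{ odd}).
\]
Their theory $T_2$ was introduced by Dahn and Wolter \cite{DW}. It is the obvious candidate for an exponential counterpart of the theory of ordered fields, and our aim is to show that it is the right one. Every ordered field embeds in a real closed field and in Conway's field $\no$ of surreal numbers; real closed fields are model complete; non-negative polynomials are sums of squares of rational functions. We prove an exponential version of each of these statements.

The best understood non-archimedean models of $T_2$ are fields of series. Berarducci, Kuhlmann, Mantova and Matusinski \cite{BKMM}, continuing \cite{KS}, construct exponentials on bounded Hahn fields $\R((G))_\kappa$. They show that a growth condition decides whether the result is a model of the theory $T_{\exp}$ of the real exponential field $\R_{\exp}$. In their fields the exponential of an infinitesimal $\eps$ is the \emph{sum} of its Taylor series, which gives access to the theory of restricted analytic functions. An abstract ordered field has no infinite sums, and the Taylor polynomials locate $E(\eps)$ only up to an error smaller than all the powers of $\eps$. One might expect these errors to be subject to further laws. Our first result says that there are none.

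\begin{thm*}[\ref{thm:embedding} and \ref{cor:surreal}]
Every model of $T_2$ extending $\R_{\exp}$ embeds over $\R$ in an elementary extension of $\R_{\exp}$, and hence in $\no$ with Gonshor's exponential.
\end{thm*}

The role of the real closed fields is played by the models of $\Tdc$. These are the ordered fields with a function $E$ such that $E(0)=1$ and $E'=E$ which are \textbf{definably complete}, in the sense that each non-empty bounded definable set has a supremum. By \cite{FS,Hie} it is equivalent to require o-minimality. Note that $\Tdc$ is a recursively axiomatised subtheory of $T_{\exp}$. The following is our main result.

\begin{thm*}[\ref{thm:companion}]
The theory $\Tdc$ is model complete, and it is the model companion of $T_2$.
\end{thm*}

In particular, an algorithm converts each formula into an existential formula equivalent to it in $\R_{\exp}$ (Corollary~\ref{cor:effective}).

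For a more concrete consequence, call \textbf{exponential polynomial} an element of $\R[x_1,\dots,x_n,e^{\pm x_1},\dots,e^{\pm x_n}]$. Call \textbf{Taylor remainder} one of the form $e^{\ell}-p_k(\ell)$, where $k$ is odd and $\ell=r+m_1x_1+\dots+m_nx_n$ with $r\in\R$ and $m_i\in\Z$.

\begin{thm*}[Corollary~\ref{cor:hilbert}]
An exponential polynomial $f$ is non-negative on $\R^n$ if and only if
\[
h^2f=h_1^2\pi_1+\dots+h_s^2\pi_s
\]
for some exponential polynomials $h\neq0,h_1,\dots,h_s$ and some (possibly empty) products $\pi_1,\dots,\pi_s$ of Taylor remainders. The size of the identity can be bounded by a computable function of $n$ and the degree of $f$.
\end{thm*}

Let us compare these statements with earlier work. Dahn and Wolter showed that a model of $T_2$ can be extended so as to become real closed, or so as to make $E$ surjective onto the positive elements. Kovalyov \cite{Kov} has recently shown that $T_2$ proves the true universal sentences in which $\exp$ is applied only to one fixed variable, and he records as open the question whether it proves all of them. Our first theorem gives a positive answer, in any number of variables, once the diagram of $\R_{\exp}$ is added to the axioms. Without the diagram we obtain a positive answer under the real form of Schanuel's conjecture, and we show that an unconditional one would solve Tarski's decision problem (Corollary~\ref{cor:universal}).

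Wilkie \cite{Wil} proved the model completeness of the complete theory $T_{\exp}$, and Macintyre and Wilkie \cite{MW} proved its decidability under Schanuel's conjecture. Under the same conjecture Berarducci and Gallinaro \cite{BG} show that $\Tdc$ axiomatises $T_{\exp}$. Unconditionally, they prove the model completeness of the analogue of $\Tdc$ for the exponential restricted to $(-1,1)$. We use both this theorem and those of Wilkie. For the unrestricted exponential we know of no earlier unconditional proof of the model completeness of $\Tdc$, or of the effective model completeness of $\R_{\exp}$.

We now outline the proofs. The heart of the paper is an embedding of finitely generated pieces of $(\K,E)$ in Hahn fields, which turns $E(\eps)$ into the sum of its Taylor series (Proposition~\ref{prop:hahn}). We take the coarsest non-trivial convex valuation and embed the residue field by induction. The valuation has rank one, so on its maximal ideal the Taylor series converges to $E$. Finitely many errors remain, and we absorb them by moving the field of coefficients inside the Hahn field. This amounts to inverting a formal map, and Ax's theorem \cite{Ax} shows that its Jacobian does not vanish.

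In a general model of $T_2$ we cannot arrange that $E(r)=e^r$ for real $r$. We therefore allow $E$ to differ from a genuine exponential by a character with values infinitely close to $1$. Such a \textbf{twist} is invisible to the derivations which kill the values of the character. This remark lets us untwist the exponential on the finite elements (Section~\ref{sec:twists}). The infinite elements are then treated by the method of Ressayre \cite{Res} and van den Dries, Macintyre and Marker \cite{DMM}. In the last section we use derivations once more to answer a question raised in \cite[\S2.6]{BKMM}.

\section{Preliminaries}

\subsection{Valuations and Hahn fields}
In an ordered field $\K$ we write $O(1)$ for the convex hull of $\Z$ (the \textbf{finite} elements), $o(1)$ for its maximal ideal, $\st:O(1)\to\R$ for the standard part, and $v$ for the associated valuation, with value group $v(\K)$. The relations $x\preceq y$, $x\prec y$, $x\asymp y$ and $x\sim y$ mean respectively $x\in yO(1)$, $x\in y\,o(1)$, $x\preceq y\preceq x$ and $x\in y(1+o(1))$.

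An $\aleph_1$-saturated real closed field contains a copy of $\R$. When we write $\R\subseteq\K$, one such copy has been fixed, so that $O(1)=\R\oplus o(1)$.

A \textbf{valuation ideal} of $\K$ is the maximal ideal $\m$ of some convex subring. Then $\m\subseteq o(1)$, and $\eps\prec x^n$ whenever $\eps\in\m$, $x\notin\m$ and $n\in\N$. If $L\supseteq\K$ is an ordered field, the convex hull of that subring in $L$ has a maximal ideal $\m_L$ with $\m_L\cap\K=\m$. If $\K$ is real closed, the group $1+\m$ is divisible. In that case a morphism into $1+\m$ extends from any subgroup of an abelian group to the whole group.

We refer to \cite[\S2]{BKMM} for the Hahn field $\rf((G))$ and its subfield $\rf((G))_\kappa$ of series with fewer than $\kappa$ terms. Here $G$ is always divisible and $\kappa$ is regular and uncountable. Formal power series over $\rf$ can be evaluated at series whose monomials are all $<1$, and evaluation respects sums, products and composition.

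\begin{fact}[\cite{Kap}]\label{fact:kaplansky}
Let $F$ be a real closed field with a convex subring, with residue field $\overline F$ and value group $G$, and let $F_0$ be a subfield of that subring. There is an embedding of ordered valued fields $F\to\overline F((G))$ which induces the identity on $\overline F$ and sends each element of $F_0$ to its residue.
\end{fact}

\subsection{Taylor fields}
It is convenient to allow partial exponentials.

\begin{defn}
A \textbf{Taylor map} on an ordered field $\K$ is a morphism $E$ from a subgroup $A$ of $(\K,+)$ to $\K^\times$ such that $E(x)\geq p_n(x)$ for all $x\in A$ and all odd $n$. We call $(\K,E)$ a \textbf{Taylor field}. It is \textbf{restricted} if $\K$ is real closed and $A=O(1)$. It is \textbf{full} if $\K$ is real closed, $A=\K$ and $E(\K)=\K^{>0}$. An \textbf{embedding} of Taylor fields is an embedding of ordered fields which sends the graph of the first map into the graph of the second.
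\end{defn}

The models of $T_2$ are the Taylor fields with $A=\K$. The translation of such axioms into valuation theory goes back to \cite{KK}.

\begin{lem}\label{lem:taylor}
A morphism $E:A\to\K^\times$ is a Taylor map if and only if, for all $x\in A$ and $n\in\N$:
\begin{enumerate}
\item[(T1)] if $x\prec1$, then $E(x)-p_n(x)\preceq x^{n+1}$;
\item[(T2)] if $x\preceq1$, then $E(x)$ is finite and $\st E(x)=e^{\st x}$;
\item[(T3)] if $x>\N$, then $E(x)>x^n$.
\end{enumerate}
A Taylor map is positive and strictly increasing. If $\K$ is real closed, it extends to a Taylor map on $\Q A$.
\end{lem}

\begin{proof}
Let $E$ be a Taylor map. We have $E(x)>1$ for $x>0$, so $E$ is positive and strictly increasing, and (T3) is clear. For finite $x$ and large odd $n$,
\[
p_n(x)\leq E(x)\leq 1/p_n(-x).
\]
This gives (T2). It also gives (T1), because $p_n(X)p_n(-X)\equiv1$ modulo $X^{n+1}$.

Conversely, assume (T1)--(T3), and let $n$ be odd and $x\neq0$. If $x\prec1$, then $E(x)-p_n(x)\sim x^{n+1}/(n+1)!>0$. If $x\asymp1$, we use (T2) and the strict inequality $e^r>p_n(r)$ for real $r\neq0$. If $x$ is infinite we use (T3), noting that $p_n(x)<0<E(x)$ when $x<0$.

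Finally, put $E(x/k)=E(x)^{1/k}$. Conditions (T2) and (T3) persist. So does (T1), because $p_n(X/k)^k\equiv p_n(X)$ modulo $X^{n+1}$, and $a^k-b^k\asymp a-b$ for $a,b\sim1$.
\end{proof}

\subsection{Real exponentiation and definable completeness}
Let $T_e$ be the theory of the real field with $\exp$ restricted to $(-1,1)$, and let $T_{an}$ be its theory with all restricted analytic functions. We view a model of $T_e$ as a restricted Taylor field by putting $\exp(x)=\exp(x/n)^n$ for $|x|<n$. Conversely, we call a Taylor field with $A\supseteq O(1)$ a model of $T_e$ if it becomes one when $E$ is restricted to $(-1,1)$. We write $M\langle x\rangle$ for the definable closure of $M\cup\{x\}$ in the sense of $T_e$.

\begin{fact}\label{fact:Te}
We have:
\begin{enumerate}
\item $T_e$ and $T_{\exp}$ are model complete and o-minimal \cite{Wil}.
\item If $\rf\models T_{an}$, then $\rf((G))$ and $\rf((G))_\kappa$ are models of $T_e$, with
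\begin{equation}\label{eq:hahn-exp}
\exp(a+\eps)=\exp(a)\sum_{n\in\N}\frac{\eps^n}{n!}
\end{equation}
for finite $a\in\rf$ and $\eps$ with all monomials $<1$ (\cite{DMM}, \cite[Fact 2.9]{BKMM}).
\item A full Taylor field which is a model of $T_e$ is a model of $T_{\exp}$ \cite{Res,DMM}.
\item Let $M\subseteq N$ be models of $T_e$ and let $x\in N$. Then $v(M\langle x\rangle)/v(M)$ has dimension at most $1$ over $\Q$. If it is non-zero, then $v(x-a)\notin v(M)$ for some $a\in M$ (\cite[\S5]{vdD}, \cite[Proposition 9.2]{DS}).
\end{enumerate}
\end{fact}

By compactness, every model of $T_e$ has an elementary extension which can be expanded to a model of $T_{an}$. Let $T_e^{dc}$ be the theory of definably complete ordered fields with a function $E$ on $(-1,1)$ such that $E(0)=1$ and $E'=E$.

\begin{fact}\label{fact:dc}
We have:
\begin{enumerate}
\item The models of $\Tdc$ are o-minimal \cite{FS,Hie}. They are full Taylor fields, by Taylor's formula (see \cite[\S\S3--4]{BG}).
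\item $T_e^{dc}$ is model complete \cite{BG}.
\end{enumerate}
\end{fact}

\subsection{Derivations}
Let $(\K,E)$ be a Taylor field with $A\supseteq O(1)$. A derivation $\partial:\K\to\K$ is \textbf{exponential} if $\partial E(x)=E(x)\partial x$ for all finite $x$. The next lemma is known (see \cite{JW}), but we include a proof.

\begin{lem}\label{lem:derivations}
Let $N$ be an o-minimal model of $T_e^{dc}$, let $B\subseteq N$ and let $a\in N$.
\begin{enumerate}
\item If $a\notin\dcl(B)$, some exponential derivation of $N$ vanishes on $B$ and not at $a$.
\item If $N\models T_e$, every exponential derivation of $N$ vanishing on $B$ vanishes on $\dcl(B)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Complete $a$ to a $\dcl$-basis of $N$ over $B$. Each element of $N$ has the form $f(a,\bar c)$, where $f$ is $B$-definable and $\bar c$ lists other members of the basis. As $(a,\bar c)$ is generic over $B$, the function $f$ is $C^1$ near this point, and its germ there is determined by its value. So we may put $\partial(f(a,\bar c))=\frac{\partial f}{\partial x_1}(a,\bar c)$. The chain rule shows that $\partial$ is as required.

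(2) Take an elementary extension $N^*$ of $N$ which expands to a model of $T_{an}$. Given $\partial$, the map $\sigma(x)=\sum_n(\partial^nx)t^n/n!$ is an embedding of ordered fields $N\to N^*((t^\Q))$, where $t$ is a monomial $<1$. For finite $x$, both $\sigma(\exp x)$ and $\exp(\sigma x)$ are power series in $t$ with constant term $\exp x$ and logarithmic derivative $\frac{d}{dt}\sigma x$, so they are equal. By Fact~\ref{fact:Te}(1) and (2), both $\sigma$ and the inclusion are elementary embeddings. They agree on $B$, hence on $\dcl(B)$.
\end{proof}

\begin{fact}[{\cite[Theorem 3]{Ax}}]\label{fact:ax}
Let $\Delta$ be a set of derivations of a field $L$ of characteristic zero, with common kernel $C$. Let $b_1,\dots,b_n\in L$ be $\Q$-linearly independent modulo $C$, and let $u_1,\dots,u_n\in L^\times$ satisfy $\partial u_i=u_i\partial b_i$ for all $\partial\in\Delta$. Then
\[
\td(L/C)\geq n+\rank(\partial b_i)_{\partial\in\Delta,\,i\leq n}.
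\]
\end{fact}

\section{The embedding theorem}\label{sec:embedding}

\subsection{Moving the field of coefficients}
In the next two lemmas $\rf=\R((G_0))$, the elements $b_1,\dots,b_n\in\rf$ are $\Q$-linearly independent infinitesimals, and $u_i=\exp(b_i)$. The first lemma is a dual form of Ax's theorem, in the spirit of \cite{Kir}.

\begin{lem}\label{lem:jacobian}
There are commuting derivations $\partial_1,\dots,\partial_n$ of $\rf$ over $\R$ such that the matrix $(\partial_ju_i/u_i-\partial_jb_i)_{i,j}$ is invertible.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:derivations}(1), $\R$ is the common kernel of a set of exponential derivations of $\rf$. Infinitesimals which are $\Q$-linearly independent remain so modulo $\R$. Hence Fact~\ref{fact:ax} gives:
\begin{itemize}
\item[$(*)$] $s$ linearly independent infinitesimals of $\rf$, together with their exponentials, have transcendence degree at least $s$ over $\R$.
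\end{itemize}

Let $L=\R(b_1,\dots,b_n,u_1,\dots,u_n)$. Choose a transcendence basis $z_1,\dots,z_d$ of $L$ over $\R$ and complete it to one of $\rf$. The derivations $\partial_j=\partial/\partial z_j$ of $\rf$ commute, and their restrictions form a basis of the $L$-vector space of derivations of $L$ over $\R$. Let $\Delta$ be the subspace defined by the equations $\partial u_i=u_i\partial b_i$, let $\rho$ be its dimension, and let $C\subseteq L$ be its common kernel. The $n\times d$ matrix $(\partial_ju_i/u_i-\partial_jb_i)$ has rank $d-\rho$. It suffices to show that $d-\rho\geq n$, for then we can select $n$ suitable columns.

The field $C$ meets the lattice $\sum_i\Z b_i$ in a direct summand. A change of basis of the lattice affects neither $L$ nor $\Delta$. So, in proving the inequality, we may assume that $b_1,\dots,b_m$ are $\Q$-linearly independent modulo $C$ and that $b_i\in C$ for $i>m$. Then $u_i\in C$ for $i>m$, and $(*)$ gives $\td(C/\R)\geq n-m$. A member of $\Delta$ is determined by its values at $b_1,\dots,b_m$, so Fact~\ref{fact:ax} gives $\td(L/C)\geq m+\rho$. Adding up, $d\geq n+\rho$.
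\end{proof}

Now let $H=\rf((t^\R))$, with $t<1$. Let $w$ be its $t$-adic valuation, which is real valued and complete, and let $\m=\{x:w(x)>0\}$. We identify $H$ with $\R((G))$, where $G$ is the lexicographic product of $t^\R$ and $G_0$. Thus $\exp$ is defined on the finite elements of $H$, and on $\m$ it is the $t$-adic limit of the polynomials $p_n$.

\begin{lem}\label{lem:move}
Given $\delta_1,\dots,\delta_n\in\m$, there is an automorphism $\tau$ of the ordered field $H$ over $\R$ such that $\tau(x)\in x(1+\m)$ for all $x\in H$ and
\[
\tau(u_i)=u_i\exp(\delta_i+\tau(b_i)-b_i)\qquad(i=1,\dots,n).
\]
\end{lem}

\begin{proof}
Take $\partial_1,\dots,\partial_n$ from Lemma~\ref{lem:jacobian}. For $a\in\rf$ let $\lambda(a)=\sum_{\alpha\in\N^n}(\partial^\alpha a)Y^\alpha/\alpha!$, a power series in $Y=(Y_1,\dots,Y_n)$, and put
\[
\Phi_i(Y)=\log\bigl(\lambda(u_i)/u_i\bigr)-\bigl(\lambda(b_i)-b_i\bigr)\in\rf[[Y]].
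\]
The formal map $\Phi=(\Phi_1,\dots,\Phi_n)$ has no constant term, and its linear part is the matrix of Lemma~\ref{lem:jacobian}. So it has a compositional inverse. Evaluating the inverse at $\delta=(\delta_1,\dots,\delta_n)$, we find $y\in\m^n$ with $\Phi(y)=\delta$.

Let each $\partial_j$ act on the coefficients of the series in $\rf((t^\R))$. We obtain commuting derivations of $H$ which do not decrease $w$. Hence
\[
\tau(x)=\sum_{\alpha\in\N^n}\frac{\partial^\alpha x}{\alpha!}\,y^\alpha
\]
converges, and by the Leibniz rule it defines a ring morphism $H\to H$ over $\R$. The additive map $\mathrm{id}-\tau$ increases $w$ by at least $\min_jw(y_j)>0$. Therefore $\tau(x)\in x(1+\m)$, the map $\tau$ preserves the order, and $\sum_k(\mathrm{id}-\tau)^k$ is its inverse. The required equations are a restatement of $\Phi(y)=\delta$.
\end{proof}

\subsection{The infinitesimal part}

\begin{prop}\label{prop:hahn}
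Let $F\supseteq\R$ be a real closed field of finite transcendence degree over $\R$. Let $E$ be a Taylor map on $F$ whose domain $V$ is a finite dimensional $\Q$-subspace of $o(1)$. Then $(F,E)$ embeds over $\R$ in $(\R((G)),\exp)$ for some $G$.
\end{prop}

\begin{proof}
We use induction on $\td(F/\R)$, the case $F=\R$ being trivial. If $F\neq\R$, then $v(F)$ is non-trivial and of finite rank, so $F$ has a largest proper convex subring. The corresponding value group is archimedean. The residue field $\overline F$ is a real closed extension of $\R$ of smaller transcendence degree. Since $E(x)-1\preceq x$, the map $E$ induces a map $\overline E$ on the image $\overline V$ of $V$ in $\overline F$. Taylor's inequalities pass to the residues, so by induction we may assume that $\overline F\subseteq\rf=\R((G_0))$ and that $\overline E=\exp$ on $\overline V$.

By Fact~\ref{fact:kaplansky} we may regard $F$ as a valued subfield of $H=\rf((t^\R))$, compatibly with the given copies of $\R$ and with the inclusion of the residue fields. If $x\in V\cap\m$, then (T1) gives $w(E(x)-p_k(x))\geq(k+1)w(x)$ for all $k$. As $w$ is real valued, it follows that $E(x)=\exp(x)$.

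Choose $x_1,\dots,x_n\in V$ whose residues $b_1,\dots,b_n\in\rf$ form a basis of $\overline V$. Both $E(x_i)$ and $\exp(x_i)$ have residue $u_i=\exp(b_i)$, so
\[
E(x_i)=\exp(x_i+\delta_i)\quad\text{for some }\delta_i\in\m.
\]
Let $\tau$ be given by Lemma~\ref{lem:move}, and let $\sigma=\tau^{-1}$. We claim that $\tau(\exp(\sigma x))=E(x)$ for all $x\in V$.

Since $\tau$ preserves $w$, it commutes with $\exp$ on $\m$. This proves the claim for $x\in V\cap\m$. Moreover $\sigma x_i-b_i\in\m$, so
\begin{align*}
\tau(\exp(\sigma x_i))&=\tau\bigl(u_i\exp(\sigma x_i-b_i)\bigr)=\tau(u_i)\exp(x_i-\tau b_i)\\
&=u_i\exp(\delta_i+x_i-b_i)=E(x_i).
\end{align*}
The elements $x_i$ and $V\cap\m$ span $V$ over $\Q$, and both sides of the claim are morphisms into the torsion free group $H^{>0}$. The claim follows, and $\sigma|_F$ is the desired embedding.
\end{proof}

\subsection{The infinite part}

\begin{lem}\label{lem:infinite}
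Let $N\models T_e$, and let $E$ be a Taylor map on $N$ which extends the restricted exponential and whose domain is a $\Q$-subspace $A\supseteq O(1)$. Then $(N,E)$ embeds in a model of $T_{\exp}$.
\end{lem}

\begin{proof}
We show how to add a given $a\in N\setminus A$ to the domain of $E$, or a given $b\in N^{>0}\setminus E(A)$ to its image, after passing to an elementary extension of the $T_e$-structure $N$. A chain of such extensions leads to a full Taylor field, and we conclude by Fact~\ref{fact:Te}(3).

Call $d\in A$ \emph{low} if $d<a$ (respectively, if $E(d)<b$), and \emph{high} otherwise. We look for the missing member of the pair $(a,b)$ so that $b>0$ and, for all $n\geq1$,
\begin{equation}\label{eq:pair}
\begin{aligned}
a-d&>n,&\quad b/E(d)&>(a-d)^n&&\text{for $d$ low},\\
d-a&>n,&\quad E(d)/b&>(d-a)^n&&\text{for $d$ high}.
\end{aligned}
\end{equation}
Suppose it has been found in an elementary extension. Put $E(d+x+qa)=E(d)\exp(x)b^q$ for $d\in A$, $x$ finite and $q\in\Q$. This is well defined and satisfies (T1)--(T3), by \eqref{eq:pair}. By compactness, it remains to satisfy \eqref{eq:pair} in $N$ for a fixed $n$ and finitely many $d$.

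Suppose $a$ is given. All the differences $a-d$ are infinite, since $O(1)\subseteq A$. If $d$ is low and $d'$ is high, then $E(d'-d)>(d'-d)^{2n}>(a-d)^n(d'-a)^n$. So each lower bound imposed on $b$ is smaller than each upper bound, and $b$ exists.

Suppose $b$ is given. Let $\alpha_d$ be $(b/E(d))^{1/n}$ for low $d$, and $(E(d)/b)^{1/n}$ for high $d$. It is infinite, because $E(A)$ contains all the positive elements $\asymp1$. We need a point lying in the intervals $(d+n,d+\alpha_d)$ for low $d$ and $(d-\alpha_d,d-n)$ for high $d$. It suffices to check that any two of them meet. If $d<d'$ are both low, then
\[
\alpha_d=\alpha_{d'}E\Bigl(\frac{d'-d}{n}\Bigr)\geq\alpha_{d'}\Bigl(1+\frac{d'-d}{n}\Bigr)>n+d'-d,
\]
as required. The case of two high elements is symmetric. If $d$ is low and $d'$ is high, then $\alpha_d\alpha_{d'}=E(d'-d)^{1/n}$. Hence $d'-d$ is infinite and $\alpha_d\alpha_{d'}>(d'-d)^2$. So $2n<d'-d<\alpha_d+\alpha_{d'}$, and again the intervals meet.
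\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{thm:embedding}
Let $(\K,E)$ be a Taylor field with $\R\subseteq\K$, and let $A$ be the domain of $E$. The ordered field $\K$ embeds over $\R$ in an elementary extension $(N,\exp)$ of $\R_{\exp}$ in such a way that:
\begin{enumerate}
\item $E(x)\sim\exp(x)$ for all $x\in A$, with equality when $x\prec1$;
\item if $E$ extends the real exponential, then $E(x)=\exp(x)$ for all $x\in A$.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma~\ref{lem:taylor} we may assume that $\K$ is real closed and $A$ is a $\Q$-subspace. Consider the theory consisting of $T_e$, the diagram of the ordered field $\K$, the equations $\exp(r)=e^r$ for real $r\in(-1,1)$, and the equations $\exp(x)=E(x)$ for $x\in A\cap o(1)$. Each finite part of it has a model, by Proposition~\ref{prop:hahn} and Fact~\ref{fact:Te}(2). Let $N_0\supseteq\K$ be a model of the whole theory.

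Write $A=A'\oplus(A\cap O(1))$ with $A'$ a $\Q$-subspace. The map $a+x\mapsto E(a)\exp(x)$, for $a\in A'$ and finite $x\in N_0$, is a Taylor map on $N_0$. By Lemma~\ref{lem:infinite} it extends to the exponential of a model $N$ of $T_{\exp}$, which is an elementary extension of $\R_{\exp}$ by model completeness. Now $E=\exp$ on $A'$ and on $A\cap o(1)$, while $E\sim\exp$ on $A\cap O(1)$ by (T2). This proves (1). In case (2) we have $A=A'\oplus\R\oplus(A\cap o(1))$, and equality holds on each summand.
\end{proof}

\begin{cor}\label{cor:surreal}
Let $\K\supseteq\R$ be an ordered field (a set), and let $E:(\K,+)\to\K^\times$ be a morphism extending the real exponential. Then $(\K,E)$ embeds over $\R$ in $(\no,\exp)$ if and only if it satisfies Taylor's inequalities.
\end{cor}

\begin{proof}
By \cite{DE}, for regular uncountable $\kappa$ the surreals of length $<\kappa$ form an elementary extension $\no(\kappa)$ of $\R_{\exp}$. So the condition is necessary. The field $\no(\kappa)$ fills every cut between subsets of size $<\kappa$, so it is $\kappa$-saturated by o-minimality. For large $\kappa$ it therefore contains a copy over $\R$ of the field $N$ of Theorem~\ref{thm:embedding}.
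\end{proof}

\section{Twists and closed fields}\label{sec:twists}

\subsection{Twisting an exponential}

\begin{defn}
Let $(\K,E)$ be a restricted or full Taylor field, and let $A$ be the domain of $E$. A \textbf{twist} of $E$ is a product $E\chi$, where $\chi:A\to1+\m$ is a morphism with $\chi(\m)=\{1\}$, for some valuation ideal $\m$.
\end{defn}

\begin{lem}\label{lem:twist}
A twist of a restricted (respectively, full) Taylor field is a restricted (respectively, full) Taylor field.
\end{lem}

\begin{proof}
Conditions (T2) and (T3) are clearly preserved. For (T1), note that $\chi(x)=1$ if $x\in\m$, while $\chi(x)-1\prec x^{n+1}$ if $x\notin\m$. Now let $\K$ be full and let $x\in\K$. We can write $\chi(x)=E(\eps)$, and then $\eps\asymp\chi(x)-1$ lies in $\m$. So $(E\chi)(x-\eps)=E(x)$, and $E\chi$ is onto $\K^{>0}$.
\end{proof}

If $\R\subseteq\K$, we define the \textbf{untwisted exponential} $E_0:O(1)\to\K$ by
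\[
E_0(r+\eps)=e^rE(\eps)\qquad(r\in\R,\ \eps\prec1).
\]
By (T2) it is a twist of $E|_{O(1)}$, with $\m=o(1)$.

\subsection{Closed fields}
We shall need to know that $(\K,E_0)\models T_e$ when $E$ is obtained from a model of $T_{\exp}$ by a twist with respect to some \emph{other} valuation ideal. To this end we describe the models of $T_e$ by a property which is insensitive to all twists.

\begin{defn}
A restricted Taylor field $\K$ is \textbf{closed} if, for every restricted Taylor field $L$ extending $\K$ and every $a\in L\setminus\K$, some exponential derivation of $L$ vanishes on $\K$ and not at $a$. A full Taylor field is \textbf{closed} if its restriction to $O(1)$ is.
\end{defn}

\begin{rem}\label{rem:project}
It is enough to find such a derivation $\partial$ on some extension $N$ of $L$. Indeed, we can then compose $\partial|_L$ with an $L$-linear map $N\to L$ which does not vanish at $\partial a$.
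\end{rem}

\begin{lem}\label{lem:closed-twist}
A twist of a closed field is closed.
\end{lem}

\begin{proof}
Let $(\K,E)$ be restricted and closed, and let $(L,E_L)$ be a restricted extension of a twist $(\K,E\chi)$. Since $\m_L\cap\K=\m$, we can extend $\chi$ to a morphism $\chi_L$ on the finite elements of $L$ which is trivial on $\m_L$ and still takes its values in $1+\m\subseteq\K$. By Lemma~\ref{lem:twist}, $(L,E_L/\chi_L)$ is a restricted Taylor field, and it extends $(\K,E)$. A derivation vanishing on $\K$ kills the values of $\chi_L$. So it is exponential for $E_L$ if and only if it is exponential for $E_L/\chi_L$, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:closed}
A restricted or full Taylor field $\K\supseteq\R$ is closed if and only if $(\K,E_0)\models T_e$.
\end{prop}

\begin{proof}
The maps $E|_{O(1)}$ and $E_0$ are twists of each other, so by Lemma~\ref{lem:closed-twist} we may assume that $E=E_0$. By Theorem~\ref{thm:embedding}(2), every restricted extension $L$ of $\K$ embeds in some $N\models T_e$.

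Suppose $\K$ is closed, and take $L=\K$. By Lemma~\ref{lem:derivations}(2), $\K$ is definably closed in $N$. Since $T_e$ has definable Skolem functions, $\K$ is an elementary substructure.

Conversely, suppose $\K\models T_e$ and let $L$ be arbitrary. By model completeness $\K$ is definably closed in $N$. We conclude by Lemma~\ref{lem:derivations}(1) and Remark~\ref{rem:project}.
\end{proof}

\section{The model companion}

\subsection{A back and forth argument}
The following proof adapts the one in \cite[\S4]{DMM}. The difference is that the o-minimal structure in the background is given by $E_0$, rather than by a restriction of $E$.

\begin{prop}\label{prop:back-and-forth}
Let $N$ and $N'$ be closed full Taylor fields extending a closed full Taylor field $\K\supseteq\R$. Suppose they are $\kappa$-saturated, where $\kappa>|\K|$. Then $N$ and $N'$ are elementarily equivalent over $\K$. Moreover, if $x\in N$ and $x'\in N'$ realise the same cut over $\K$, they have the same type over $\K$.
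\end{prop}

\begin{proof}
By Proposition~\ref{prop:closed}, the map $E_0$ makes $\K$, $N$ and $N'$ into models of $T_e$. Write $\log$ for the inverse of $E$. We consider $T_e$-embeddings $f:M\to N'$ over $\K$, where $M\models T_e$ is a substructure of $(N,E_0)$ containing $\K$ and $|M|<\kappa$. By o-minimality and model completeness, if $z\in N\setminus M$ and $z'\in N'$ realise corresponding cuts, then $f$ extends to $M\langle z\rangle$ with $z\mapsto z'$.

Call $f$ \emph{good} if $\log(M^{>0})\subseteq M$ and $f$ commutes with $\log$. Call it \emph{very good} if moreover $E(M)\subseteq M$. The identity of $\K$ is very good. For $r\in\R$ and $\eps\prec1$ we have $E(r+\eps)=E(r)E_0(\eps)$ and, if $r>0$, $\log(r(1+\eps))=\log(r)+E_0^{-1}(1+\eps)$. Since $E(r)$ and $\log(r)$ lie in $\K$, every $M$ as above is closed under $E$ on finite elements and under $\log$ on positive elements $\asymp1$, and every $f$ commutes with these operations. Hence:
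\begin{itemize}
\item[$(\dagger)$] $f$ is good provided that $\log y\in M$ and $f(\log y)=\log f(y)$ for all $y$ in some subset of $M^{>0}$ whose values span $v(M)$ over $\Q$.
\end{itemize}

\emph{Step 1: a good map extends to a very good one.}
Let $f$ be good and let $a\in M$ with $E(a)\notin M$. If $E(a)\asymp m$ with $m\in M^{>0}$, then $a-\log m$ is finite and $E(a)=mE(a-\log m)\in M$. So $v(E(a))\notin v(M)$. As $E(a)<m$ is equivalent to $a<\log m$, the elements $E(a)$ and $E(f(a))$ realise corresponding cuts. The resulting extension of $f$ to $M\langle E(a)\rangle$ is good, by Fact~\ref{fact:Te}(4) and $(\dagger)$. Iterating and taking unions, we reach a very good map on a field of the same cardinality.

\emph{Step 2: if $f$ is very good and $x\in N\setminus M$, $x'\in N'$ realise corresponding cuts, then some very good extension of $f$ sends $x$ to $x'$.}
We identify $M$ with $f(M)$. We define inductively $z_n\in N\setminus M$ and $z_n'\in N'\setminus M$ in the same cut over $M$, starting with $z_0=x$ and $z_0'=x'$. If $v(M\langle z_n\rangle)=v(M)$, we stop. Otherwise Fact~\ref{fact:Te}(4) gives $a_n\in M$ with $v(z_n-a_n)\notin v(M)$. We let $y_n$ be whichever of $|z_n-a_n|$ and $|z_n-a_n|^{-1}$ is infinite, and we put $z_{n+1}=\log y_n$. The same operations applied to $z_n'$ give $y_n'$ and $z_{n+1}'$. These realise the same cuts as $y_n$ and $z_{n+1}$, because $M$ is closed under $E$ and $\log$.

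Suppose the process stops at $z_n$. The extension of $f$ given by $z_n\mapsto z_n'$ is good by $(\dagger)$, and Step 1 makes it very good. We recover $x$ from $z_n$, and $x'$ from $z_n'$, by the same sequence of exponentials and field operations over $M$. So $x$ is sent to $x'$.

Suppose the process does not stop. The difference $\log y_n-a_{n+1}$ is infinite, for otherwise $y_n\asymp E(a_{n+1})\in M$. Thus
\begin{equation}\label{eq:logs}
\log y_n=a_{n+1}+s_ny_{n+1},\qquad s_n=\pm1.
\end{equation}
As $y_{n+1}\not\asymp a_{n+1}$, we have $y_{n+1}\preceq\log y_n\prec y_n$. The same holds for the elements $y_n'$, with the same signs. Consider a product $\mu=my_j^{q_j}\cdots y_n^{q_n}$, with $m\in M^{>0}$, $q_i\in\Q$ and $q_j\neq0$. By \eqref{eq:logs},
\[
\log\mu=c+q_js_jy_{j+1}+\dots+q_ns_ny_{n+1}\quad\text{with }c\in M.
\]
Since $c\not\asymp y_{j+1}$, this element is infinite. It has the sign of $c$ if $y_{j+1}\prec c$, and the sign of $q_js_j$ otherwise. Which case occurs depends only on the cut of $y_{j+1}$ over $M$. So $\mu$ and the corresponding product $\mu'$ in $N'$ are either both infinite or both infinitesimal.

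In particular the values $v(y_n)$ are $\Q$-linearly independent modulo $v(M)$. Let $M_0=M$ and $M_{n+1}=M_n\langle y_n\rangle$. By Fact~\ref{fact:Te}(4) and induction, $v(M_n)$ is spanned by $v(M)$ and $v(y_0),\dots,v(y_{n-1})$. So every positive element of $M_n$ is $\asymp my_0^{q_0}\cdots y_{n-1}^{q_{n-1}}$ for suitable $m$ and $q_i$. By the previous paragraph, once $f$ has been extended to $M_n$ with $y_i\mapsto y_i'$ for $i<n$, the elements $y_n$ and $y_n'$ realise corresponding cuts. We thus extend $f$ to $\bigcup_nM_n$ with $y_n\mapsto y_n'$ for all $n$, and hence with $x\mapsto x'$. This extension is good by \eqref{eq:logs} and $(\dagger)$, and we apply Step 1.

By saturation, every cut over the domain or the image of a very good map is realised. By Step 2 and its mirror image, the very good maps form a back and forth system between $(N,E)$ and $(N',E)$. They are therefore elementary, and both assertions follow.
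\end{proof}

\subsection{Definably complete extensions}

\begin{thm}\label{thm:extension}
Every Taylor field embeds in a model of $\Tdc$.
\end{thm}

\begin{proof}
Let $E$ be the given Taylor map, with domain $A$. Enlarging the underlying ordered field, we may assume that it contains $\R$. Embed it in $(\K,\exp)\succcurlyeq\R_{\exp}$ as in Theorem~\ref{thm:embedding}(1). The morphism $E/\exp:A\to1+o(1)$ is trivial on $A\cap o(1)$, so it extends to a morphism $\chi:\K\to1+o(1)$ trivial on $\m=o(1)$. Then $E_1=\exp\cdot\chi$ is a twist of $\exp$ which extends $E$. The inequalities $1+x\leq E_1(x)\leq1/(1-x)$, valid for $x<1$, give $E_1'=E_1$. It remains to show that $(\K,E_1)$ is o-minimal.

Take a $\kappa$-saturated elementary extension $N$ of the structure $(\K,\exp,\m,\chi)$, with $\kappa>|\K|$. In $N$ the predicate $\m$ is no longer $o(1)$, but it is still a valuation ideal, and $E_1$ is still a twist of $\exp$. By Proposition~\ref{prop:closed}, $(\K,\exp)$ and $(N,\exp)$ are closed. By Lemmas~\ref{lem:twist} and~\ref{lem:closed-twist}, $(\K,E_1)$ and $(N,E_1)$ are closed full Taylor fields. Proposition~\ref{prop:back-and-forth}, with $N'=N$, shows that every $1$-type over $(\K,E_1)$ is determined by its cut. By compactness, every definable subset of $\K$ is a finite union of points and intervals.
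\end{proof}

\begin{cor}\label{cor:dc-closed}
Every model of $\Tdc$ is closed.
\end{cor}

\begin{proof}
Let $\K\models\Tdc$ and let $L$ be a restricted Taylor field extending $(\K,E|_{O(1)})$. By Theorem~\ref{thm:extension}, $L$ embeds in some $N\models\Tdc$. When the exponentials are restricted to $(-1,1)$, the fields $\K\subseteq N$ become o-minimal models of $T_e^{dc}$. By Fact~\ref{fact:dc}(2), $\K$ is definably closed in $N$ in this language. Now apply Lemma~\ref{lem:derivations}(1) and Remark~\ref{rem:project}.
\end{proof}

\subsection{Model completeness}

\begin{thm}\label{thm:companion}
The theory $\Tdc$ is model complete, and it is the model companion of $T_2$.
\end{thm}

\begin{proof}
Let $\K\subseteq L$ be models of $\Tdc$. To prove that the inclusion is elementary, we may replace the pair $(L,\K)$ by an $\aleph_1$-saturated elementary extension, and so assume that $\R\subseteq\K$. Take $\kappa$-saturated elementary extensions $N$ of $\K$ and $N'$ of $L$, with $\kappa>|\K|$. By Corollary~\ref{cor:dc-closed}, the fields $\K$, $N$ and $N'$ are closed. By Proposition~\ref{prop:back-and-forth}, $N$ and $N'$ satisfy the same sentences with parameters in $\K$. Hence so do $\K$ and $L$.

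Finally, $\Tdc$ implies $T_2$, and every model of $T_2$ embeds in a model of $\Tdc$ by Theorem~\ref{thm:extension}.
\end{proof}

\begin{cor}\label{cor:effective}
There is an algorithm which, given a formula, returns an existential formula equivalent to it in $\R_{\exp}$.
\end{cor}

\begin{proof}
Enumerate the theorems of $\Tdc$ until such an equivalence appears.
\end{proof}

\begin{cor}\label{cor:universal}
The theories $T_2$ and $\Tdc$ have the same universal consequences. Moreover, $T_2$ proves all the universal sentences true in $\R_{\exp}$ if and only if $\Tdc$ is complete. This holds under the real form of Schanuel's conjecture, and it implies that $T_{\exp}$ is decidable.
\end{cor}

\begin{proof}
The first assertion follows from Theorem~\ref{thm:companion}, and it gives one half of the equivalence. If $T_2$ proves the universal theory of $\R_{\exp}$, then every model of $\Tdc$ embeds in a model of $T_{\exp}$. The embedding is elementary, so $\Tdc$ is complete. Completeness under Schanuel's conjecture is the main result of \cite{BG}, and a complete recursively axiomatised theory is decidable.
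\end{proof}

\section{Positive exponential polynomials}

Let $M\models\Tdc$, for instance $M=\R_{\exp}$, and let $X$ and $Y$ be $n$-tuples of variables. Each $f\in M[X,Y,Y^{-1}]$ defines a function $\hat f(x)=f(x,E(x_1),\dots,E(x_n))$ on $M^n$. The \textbf{degree} of $f$ is the largest sum of the absolute values of the exponents in one of its monomials. For $r\in M$, $m\in\Z^n$ and odd $k$ we have the Taylor remainder
\[
\rho_{r,m,k}=E(r)Y^m-p_k(r+m\cdot X).
\]

Given $g_1,\dots,g_q\in M[X,Y,Y^{-1}]$, let $P$ be the preordering generated by the $g_i$ and the Taylor remainders. Its elements are the finite sums of terms $h^2\pi$, where $\pi$ is a product of generators. Such a sum has \textbf{size} at most $D$ if $D$ bounds the number of terms, the degrees of the $h$, the number of factors of each $\pi$, and the integers $k$ and $|m_i|$ of the remainders that occur.

\begin{thm}\label{thm:positiv}
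For $f\in M[X,Y,Y^{-1}]$ the following are equivalent:
\begin{enumerate}
\item $\hat f(x)\geq0$ for all $x\in M^n$ such that $\hat g_1(x)\geq0,\dots,\hat g_q(x)\geq0$;
\item $s_1f=f^{2l}+s_2$ for some $s_1,s_2\in P$ and $l\in\N$.
\end{enumerate}
Moreover, $l$ and the sizes of $s_1,s_2$ can be bounded by a computable function of $n$, $q$ and the degrees of $f,g_1,\dots,g_q$.
\end{thm}

\begin{proof}
The members of $P$ are non-negative at the points considered in (1), so (2) implies (1).

Suppose (2) fails. By the abstract Positivstellensatz \cite[Proposition 4.4.1]{BCR}, there is a ring morphism $\varphi$ from $M[X,Y,Y^{-1}]$ to an ordered field $\K$ with $\varphi(P)\geq0$ and $\varphi(f)<0$. As $M$ is real closed, we may treat $\varphi|_M$ as an inclusion of ordered fields. Let $x=\varphi(X)$ and $y=\varphi(Y)$, and put
\[
E(r+m\cdot x)=E(r)y^m\qquad(r\in M,\ m\in\Z^n).
\]
This is well defined. Indeed, if $r+m\cdot x=0$, the remainders $\rho_{r,m,1}$ and $\rho_{-r,-m,1}$ show that $E(r)y^m$ and its inverse are both $\geq1$. The remainders also show that $(\K,E)$ is a Taylor field. By Theorems~\ref{thm:extension} and~\ref{thm:companion} it embeds in an elementary extension of $M$. There the point $x$ violates (1), so (1) also fails in $M$.

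For the bounds, fix $n$, $q$ and bounds on the degrees. Condition (1) is a formula $\psi$ in the coefficients of $f,g_1,\dots,g_q$. For each $D$, the existence of an identity (2) with $l$ and the sizes at most $D$ is also a formula $\theta_D$ in these coefficients: one quantifies over the constants $r$ and the coefficients of the polynomials $h$. The formulas $\theta_D$ become weaker as $D$ grows, and in every model of $\Tdc$ each tuple satisfying $\psi$ satisfies some $\theta_D$. By compactness, $\Tdc\vdash\psi\to\theta_D$ for some $D$. We find such a $D$ by searching for a proof.
\end{proof}

Iterated exponentials are covered as well, by naming the subterms with new variables and listing their defining equations among the constraints. For $M=\R_{\exp}$ the equivalence, without the bounds, needs only Theorem~\ref{thm:embedding}(2).

\begin{cor}\label{cor:hilbert}
An exponential polynomial $f$ is non-negative on $\R^n$ if and only if $h^2f=\sum_jh_j^2\pi_j$, where $h\neq0$ and the $h_j$ are exponential polynomials and the $\pi_j$ are products of Taylor remainders. The degree of $h$ and the size of the sum can be bounded by a computable function of $n$ and the degree of $f$.
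\end{cor}

\begin{proof}
The functions $x_i$ and $e^{x_i}$ are algebraically independent over $\R$, so we can identify $f$ with $\hat f$. The condition is sufficient by continuity, since $h\neq0$ on a dense set. Conversely, let $f\neq0$ be non-negative, and write $s_1f=f^{2l}+s_2$ as in Theorem~\ref{thm:positiv} with $q=0$. The right-hand side is somewhere positive, so $s_1\neq0$. Finally $s_1^2f=s_1(f^{2l}+s_2)\in P$.
\end{proof}

The remainders cannot be omitted, since $Y-1-X$ is not a sum of squares in $\R(X,Y)$.

\section{Hahn fields over models of real exponentiation}

The models of real exponentiation in \cite{BKMM} are built over coefficient fields carrying all the restricted analytic functions. In \cite[\S2.6]{BKMM} it is asked whether coefficients in a model of $T_{\exp}$ are enough, even for the restricted exponential. They are.

\begin{prop}
If $\rf\models T_e$, then \eqref{eq:hahn-exp} makes $\rf((G))_\kappa$ into a model of $T_e$. If $\rf\models T_{\exp}$, then any analytic logarithm on $\rf((G))_\kappa$ satisfying the growth axiom at infinity, in the sense of \cite[Definitions 2.10 and 2.11]{BKMM}, makes it into a model of $T_{\exp}$.
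\end{prop}

\begin{proof}
Let $\rf^*$ be an elementary extension of the $T_e$-structure $\rf$ which expands to a model of $T_{an}$. Then $\rf^*((G))_\kappa\models T_e$ by Fact~\ref{fact:Te}(2). By Lemma~\ref{lem:derivations}(1), $\rf$ is the common kernel of a set of exponential derivations of $\rf^*$. Let them act on $\rf^*((G))_\kappa$ coefficient by coefficient. They commute with infinite sums, so they are exponential by \eqref{eq:hahn-exp}, and their common kernel is $\rf((G))_\kappa$. By Lemma~\ref{lem:derivations}(2) this subfield is definably closed, hence a model of $T_e$.

In the second statement, the inverse of the logarithm is given by \eqref{eq:hahn-exp} on the convex hull of $\rf$, and it satisfies $\exp(x)>x^n$ for $x>\rf$. So we have a full Taylor field which is a model of $T_e$, and Fact~\ref{fact:Te}(3) applies.
\end{proof}

\end{document}
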